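\documentclass{amsproc}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\note}[1]{\medskip\noindent\textit{#1.}\hspace{2mm}}
\newcommand{\R}{\mathbb R}
\newcommand{\CU}{\mathcal U}
\newcommand{\CP}{\mathcal P}
\newcommand{\Mq}{\mathbb M_q(\partial\Omega)}
\newcommand{\Capq}{C_{2/q,q'}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\uv}{\underline v}

\begin{document}
\title[Precise lateral trace]{The precise lateral trace of nonnegative
solutions of the fast diffusion equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 35K67, 35C15; Secondary 35J61, 31C15}
\keywords{Fast diffusion, Widder theorem, boundary trace, Bessel capacities,
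fine topology}

\begin{abstract}
We classify the nonnegative continuous solutions of $u_t=\Delta u^m$, $0<m<1$,
in a cylinder $\Omega\times(0,T)$, when no boundary condition is imposed. For an
arbitrary domain $\Omega\subset\R^N$ we construct a lateral trace, which is a
nondecreasing family of solutions of $\Delta h=h^{1/m}$. We prove that a solution
is determined by its initial and lateral traces, and we find all lateral traces
compatible with a given initial trace. If $\Omega$ is smooth and bounded, the
lateral trace is a nondecreasing family of Borel measures on $\partial\Omega$,
outer regular in the fine topology of the Bessel capacity $C_{2m,1/(1-m)}$. This
is a Widder theorem for fast diffusion, valid for every $m\in(0,1)$.
\end{abstract}

\maketitle

\section{Introduction}
We study the nonnegative solutions of the fast diffusion equation
\begin{equation}\label{fde}
u_t=\Delta u^m,\qquad 0<m<1,
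\end{equation}
in $\Omega\times(0,T)$, where $\Omega$ is a domain in $\R^N$ and
$0<T\le\infty$. By a \emph{solution} we mean a nonnegative continuous function
which satisfies \eqref{fde} in the sense of distributions. Nothing is assumed at
$t=0$, on $\partial\Omega$ or at infinity. The problem is to describe all of
these functions.

For the heat equation the problem goes back to Widder \cite{Wi}. In a Lipschitz
cylinder the nonnegative solutions correspond to measures on the parabolic
boundary \cite{Ke}, and there is a similar representation, with the elliptic
Martin boundary, under intrinsic ultracontractivity \cite{Mu}. For \eqref{fde}
the corresponding theory (see the book \cite{DaK}) covers the cases where the
lateral boundary is absent or the lateral values are fixed in advance. The case
$\Omega=\R^N$ was treated by Herrero and Pierre \cite{HP}, Pierre \cite{P2} and
Dahlberg and Kenig \cite{DhK}. Under a lower bound on $m$, the last paper also
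describes the solutions which vanish on the lateral boundary of a smooth
cylinder. Chasseigne and V\'azquez \cite{CV} dealt with solutions which are
infinite on the lateral boundary, for $m>(N-2)_+/N$. To the best of our
knowledge, the problem with unrestricted lateral behavior was open for every $m$,
even in a ball.

Put $q=1/m$ and $q'=1/(1-m)$. If $h\ge0$ solves
\begin{equation}\label{ell}
-\Delta h+h^q=0\quad\text{in }\Omega,
\end{equation}
then $(t/q')^{q'}h^q$ solves \eqref{fde}. Hence any answer must contain a
classification of the solutions of \eqref{ell}. In a bounded $C^2$ domain such a
classification is known. For $q<(N+1)/(N-1)$ the solutions correspond to outer
regular Borel measures on $\partial\Omega$ \cite{LG,MV1}. For larger $q$ this is
false, and one needs the fine trace of Dynkin and Kuznetsov \cite{DK} or the
precise trace of Marcus and V\'eron \cite{MV}. The latter determines the
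solution, by a theorem of Marcus \cite{Ma} which followed work of Mselati
\cite{Ms} and Dynkin \cite{Dy} for $q\le2$.

We show that, in every domain, \eqref{ell} accounts for all the lateral behavior
of the solutions of \eqref{fde}. The statements use the following notation.

\note{Notation 1.1}
\begin{description}
\item[a] $\CU(\Omega)$ is the set of nonnegative solutions of \eqref{ell}. A
\emph{path} is a nondecreasing, left continuous map $t\mapsto h_t$ from $(0,T)$
to $\CU(\Omega)$.
\item[b] $\{D_n\}$ is a sequence of smooth bounded domains with
$\bar D_n\subset D_{n+1}$ and $\bigcup D_n=\Omega$. If
$0\le F\in W^{1,1}_\loc(\Omega)$, then $S_nF$ is the solution of \eqref{ell} in
$D_n$ with boundary data $F$.
\item[c] If $u$ is a solution of \eqref{fde}, we put
$$W(t)=W(\cdot,t)=\int_0^tu^m(\cdot,s)\,ds .$$
As $t\to0$, $u(\cdot,t)$ converges to a Radon measure $\mu$ in $\Omega$, the
\emph{initial trace} of $u$ (see Section 3).
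\item[d] A measure in $\Omega$ is \emph{admissible} if it is the initial trace of
some solution, defined on some time interval.
\end{description}

If $m>(N-2)_+/N$, every nonnegative Radon measure is admissible \cite{CV}. For
the other values of $m$, every nonnegative function in $L^r_\loc(\Omega)$ with
$r>N(1-m)/2$ is admissible, by the local estimates of \cite{BV}.

\begin{theorem}\label{t:trace}
Let $u$ be a solution of \eqref{fde}. There is a unique path $\{h_t\}$ such that,
for every $t$ outside a countable set,
\begin{equation}\label{trdef}
S_nW(t)\to h_t\quad\text{locally uniformly in }\Omega .
\end{equation}
This path does not depend on the sequence $\{D_n\}$.
\end{theorem}

We call $\{h_t\}$ the \emph{lateral trace} of $u$. The next two theorems give the
classification.

\begin{theorem}\label{t:unique}
Let $u,\tilde u$ be solutions of \eqref{fde} with the same initial trace and with
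lateral traces $\{h_t\}$, $\{\tilde h_t\}$. Then $h_t\le\tilde h_t$ for all $t$
if and only if $W(t)\le\tilde W(t)$ for all $t$. In particular, a solution is
determined by its initial and lateral traces.
\end{theorem}

\begin{theorem}\label{t:exist}
Let $\mu$ be admissible. Then the equation $-\Delta v+v^q=\mu$ has a least
nonnegative solution in $\Omega$. Let $V_\mu$ be the largest element of
$\CU(\Omega)$ lying below it. A path $\{h_t\}$ is the lateral trace of a solution
in $\Omega\times(0,T)$ with initial trace $\mu$ if and only if $h_t\ge V_\mu$ for
all $t$.
\end{theorem}

In a smooth domain the lateral trace becomes a family of boundary measures.

\note{Notation 1.2} Let $\Omega$ be bounded and of class $C^2$, $N\ge2$.
\begin{description}
\item[a] $\rho$ is the distance to $\partial\Omega$ and
$\Sigma_\beta=\{x\in\Omega:\rho(x)=\beta\}$. For small $\beta$ we identify
$\Sigma_\beta$ with $\partial\Omega$ by normal projection, and $\Sigma_\beta(Q)$
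is the part of $\Sigma_\beta$ lying over $Q\subset\partial\Omega$.
\item[b] A subset of $\partial\Omega$ is \emph{$q$-open} if it is open in the
fine topology of the Bessel capacity $\Capq$. If $m>(N-1)/(N+1)$, points have
positive capacity and this is the usual topology.
\item[c] Following \cite{MV}, a nonnegative Borel measure $\nu$ on
$\partial\Omega$, possibly unbounded, is \emph{$q$-perfect} if it is outer
regular with respect to $q$-open sets and $\nu(Q\setminus A)=\nu(Q)$ whenever $Q$
is $q$-open and $\Capq(A)=0$. These measures form the set $\Mq$. A point is
\emph{singular} for $\nu$ if all of its $q$-open neighborhoods have infinite
measure, and \emph{regular} otherwise.
\item[d] $\tr h\in\Mq$ is the precise boundary trace of $h\in\CU(\Omega)$. The
\emph{precise lateral trace} of $u$ is the family $\nu_t=\tr h_t$.
\end{description}

\begin{theorem}\label{t:smooth}
Let $\Omega$ be a bounded $C^2$ domain and let $\mu$ be admissible.

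{\rm(i)} The precise lateral trace is a bijection from the set of solutions with
initial trace $\mu$ onto the set of families $\{\nu_t\}_{0<t<T}\subset\Mq$ such
that, for every $t$, $\nu_t\ge\tr V_\mu$ and $\nu_t$ is the least upper bound of
$\{\nu_s:s<t\}$ in $\Mq$.

{\rm(ii)} Suppose that $\int\rho\,d\mu<\infty$. Then $V_\mu=0$. Let
$\xi\in\partial\Omega$ and $0<t<T$. If $\xi$ is singular for some $\nu_s$ with
$s<t$, then
$$\lim_{\beta\to0}\int_0^t\!\!\int_{\Sigma_\beta(Q)}u^m\,dS\,dr=\infty$$
for every $q$-open neighborhood $Q$ of $\xi$. If $\xi$ is regular for some
$\nu_s$ with $s>t$, these integrals remain bounded for some such $Q$.
\end{theorem}

Our last result concerns locally finite lateral data. It shows that the time
variable plays no role in the condition for solvability.

\begin{theorem}\label{t:radon}
Let $\Omega$ be a bounded $C^2$ domain, let $\mu$ be admissible with
$\int\rho\,d\mu<\infty$, and let $\ell$ be a nonnegative Radon measure on
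$\partial\Omega\times[0,T)$. There is a solution with initial trace $\mu$ such
that
\begin{equation}\label{radon}
\lim_{\beta\to0}\int_0^T\!\!\int_{\Sigma_\beta}u^m\varphi\,dS\,dt
=\int\varphi\,d\ell\qquad\forall\varphi\in C_c(\partial\Omega\times[0,T))
\end{equation}
if and only if $\ell(A\times[0,T))=0$ for every Borel set $A$ with
$\Capq(A)=0$. The solution is unique, and
$\nu_t=\ell(\,\cdot\times[0,t))$.
\end{theorem}

A link between \eqref{fde} and \eqref{ell} was exploited before by Grillo,
Muratori and Punzo \cite{GMP}, who obtained uniqueness for the Cauchy problem on
manifolds where \eqref{ell} has no nontrivial solution. In our setting this is
the case $\CU(\Omega)=\{0\}$. For $m=(N-2)/(N+2)$ the positive solutions of
\eqref{fde} are the Yamabe flows conformal to the Euclidean metric of $\Omega$.
Schulz \cite{Sc} proved a uniqueness theorem for such flows in the ball, when
they lie above the maximal separable one. Theorem \ref{t:unique} applies to all
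of them. We do not consider discontinuous weak solutions, and we do not
characterize the admissible measures when $m\le(N-2)/N$.

Our starting point is the method of \cite{MV}, where boundary values are swept
into the domain by the equation and compared by means of the extremal solutions
above a subsolution and below a supersolution. We apply it to $W(t)$. The new
observations are that certain envelopes of $W$ in the time variable are sub- and
supersolutions of equations like \eqref{ell}, with \emph{different} coefficients,
and that the solutions for different coefficients can be matched in any domain.
The uniqueness proof also uses two known devices: convex extrapolation, from
\cite{MV1}, and the comparison of potentials after a shift in time, from
\cite{P1}.

The paper is organized as follows.

\noindent\emph{Section 2} treats the elliptic equation with a source and a
variable coefficient.

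\noindent\emph{Section 3} studies the equation satisfied by $W$ and constructs
the envelopes.

\noindent\emph{Section 4} introduces the lateral trace and contains the proofs of
Theorems \ref{t:trace}, \ref{t:unique} and \ref{t:exist}.

\noindent\emph{Section 5} is devoted to smooth domains. Theorems \ref{t:smooth}
and \ref{t:radon} are proved there.

\section{The elliptic equation}
In this section $\mu$ is a fixed nonnegative Radon measure in $\Omega$.
Inequalities between functions hold almost everywhere. For $\lambda>0$ put
$$E_\lambda v=-\Delta v+\lambda^{1-q}v^q .$$
A nonnegative function $v\in L^q_\loc(\Omega)$ is a \emph{$\lambda$-subsolution},
a \emph{$\lambda$-supersolution} or a \emph{$\lambda$-solution} if, respectively,
$E_\lambda v\le\mu$, $E_\lambda v\ge\mu$ or $E_\lambda v=\mu$ in the sense of
distributions. In each case $\Delta v$ is a measure, so that
$v\in W^{1,1}_\loc(\Omega)$. When $\lambda=1$ and $\mu$ is replaced by zero, we
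speak of \emph{free} sub- and supersolutions. The set of $1$-solutions is denoted
by $\CU_\mu$.

We have $E_\Lambda v\le E_\lambda v$ for $\lambda<\Lambda$, and
$E_{k\lambda}(kv)=kE_\lambda v$. Consequently, for $\lambda<\Lambda$:
\begin{itemize}
\item a $\lambda$-subsolution is a $\Lambda$-subsolution, and a
$\Lambda$-supersolution is a $\lambda$-supersolution;
\item if $z$ is a $\Lambda$-subsolution, then $(\lambda/\Lambda)z$ is a
$\lambda$-subsolution;
\item if $y$ is a $\lambda$-supersolution, then $(\Lambda/\lambda)y$ is a
$\Lambda$-supersolution.
\end{itemize}
We assume throughout the section that a $\lambda$-supersolution exists for one
value of $\lambda$, and hence for all.

We use Kato's inequality in the following form: if $f,g\in L^1_\loc$ and
$\Delta f\ge g$, then $\Delta f_+\ge g\chi_{\{f>0\}}$. It implies the comparison
principle for sub- and supersolutions in $D_n$. For these facts see \cite{Po}.

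\subsection{Extremal solutions}
The first statement is the analogue, with a source, of \cite[Proposition
3.1]{MV}.

\begin{proposition}\label{p:extremal}
{\rm(i)} If $y$ is a $\lambda$-supersolution, there is a $\lambda$-solution
$[y]^\lambda\le y$ which dominates every $\lambda$-subsolution lying below $y$.

{\rm(ii)} If $z$ is a $\lambda$-subsolution lying below some
$\lambda$-supersolution, there is a $\lambda$-solution $[z]_\lambda\ge z$ which
is dominated by every $\lambda$-supersolution lying above $z$.

These solutions are the monotone limits of the $\lambda$-solutions in $D_n$ with
boundary data $y$ and $z$ respectively.
\end{proposition}

\begin{proof}
Let $z\le y$ be a subsolution and a supersolution, with $z=0$ in case (i). Put
$F=y$ in case (i) and $F=z$ in case (ii). The problem
$$-\Delta v+\lambda^{1-q}\min(v_+,y)^q=\mu\ \text{ in }D_n,\qquad
v=F\ \text{ on }\partial D_n$$
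has a solution $v_n$ by Schauder's theorem, because the nonlinear term is
dominated by a fixed integrable function. Kato's inequality gives
$z\le v_n\le y$, so $E_\lambda v_n=\mu$ in $D_n$. By comparison, in case (i) the
sequence decreases and $v_n$ dominates every subsolution lying below $y$. In case
(ii) it increases and $v_n$ is dominated by every supersolution lying above $z$.
It remains to let $n\to\infty$.
\end{proof}

The next lemma produces perturbations which absorb any multiple of the nonlinear
term.

\begin{lemma}\label{l:gap}
Let $z$ be a $\lambda$-subsolution and $b$ a $\lambda$-supersolution. Suppose
that $z\le Cb$ for some constant $C$, but $z\not\le b$. Then, for every $A>0$,
there is a function $e\not\equiv0$ such that
$$0\le e\le(z-b)_+,\qquad \Delta e\ge A\,b^{q-1}e .$$
\end{lemma}

\begin{proof}
Let $M>1$ be the least constant such that $z\le Mb$. For $1<s<M$ put
$e=(z-sb)_+$. Then $e\not\equiv0$ and $e\le(M-s)b$. Since $(s-1)\mu\ge0$, we have
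$\Delta(z-sb)\ge\lambda^{1-q}(z^q-sb^q)$. By Kato's inequality,
$$\Delta e\ge\lambda^{1-q}(s^q-s)\,b^q\chi_{\{e>0\}}
\ge\lambda^{1-q}\,\frac{s^q-s}{M-s}\,b^{q-1}e .$$
Take $s$ close to $M$.
\end{proof}

\subsection{Change of the coefficient}
We now match the solutions corresponding to different values of $\lambda$.

\begin{lemma}\label{l:match}
Let $\lambda<\Lambda$.

{\rm(i)} Let $z$ be a $\Lambda$-subsolution and $y$ a $\lambda$-supersolution
with $z\le y$. Then $z\le b$ for every $\Lambda$-supersolution
$b\ge[y]^\lambda$.

{\rm(ii)} Let $a$ be a $\lambda$-solution. Then $[a]_\Lambda$ exists, and every
$\lambda$-subsolution $z\le[a]_\Lambda$ satisfies $z\le a$.
\end{lemma}

\begin{proof}
(i) Put $a=[y]^\lambda$. Since $(\lambda/\Lambda)z$ is a $\lambda$-subsolution
below $y$, we have $z\le(\Lambda/\lambda)a\le(\Lambda/\lambda)b$. Suppose that
$z\not\le b$, and let $e$ be given by Lemma \ref{l:gap}. On $\{e>0\}$ we have
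$a+e\le b+e\le z$. Hence $a+e\le y$ in $\Omega$, and
$$E_\lambda(a+e)\le\mu-Ab^{q-1}e+q\lambda^{1-q}(\Lambda b/\lambda)^{q-1}e\le\mu$$
if $A$ is large. Thus $a+e\le[y]^\lambda=a$, a contradiction.

(ii) The function $(\Lambda/\lambda)a$ is a $\Lambda$-supersolution above $a$.
So $b=[a]_\Lambda$ exists and $z\le b\le(\Lambda/\lambda)a$. Suppose that
$z\not\le a$, and apply Lemma \ref{l:gap} to the pair $z,a$. On $\{e>0\}$ we have
$b-e\ge z-e\ge a$. Hence $b-e\ge a$ in $\Omega$, and
$$E_\Lambda(b-e)\ge\mu+Aa^{q-1}e-q\Lambda^{1-q}b^{q-1}e\ge\mu$$
if $A$ is large. Thus $b-e\ge[a]_\Lambda=b$, a contradiction.
\end{proof}

For $v\in\CU_\mu$ put $v^{(\lambda)}=[v]^\lambda$ if $\lambda\le1$ and
$v^{(\lambda)}=[v]_\lambda$ if $\lambda\ge1$.

\begin{theorem}\label{t:scale}
For every $\lambda>0$, the map $v\mapsto v^{(\lambda)}$ is an order isomorphism
of $\CU_\mu$ onto the set of $\lambda$-solutions. Furthermore:

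{\rm(i)} If $\lambda<\Lambda$, then
$v^{(\lambda)}\le v^{(\Lambda)}\le(\Lambda/\lambda)v^{(\lambda)}$.

{\rm(ii)} If $z$ is a $\lambda$-subsolution and $z\le v^{(\Lambda)}$ for some
$\Lambda>0$, then $z\le v^{(\lambda)}$.

{\rm(iii)} If $y$ is a $\lambda$-supersolution and $y\ge v^{(\lambda')}$ for some
$\lambda'>0$, then $y\ge v^{(\lambda)}$.

{\rm(iv)} The map $\lambda\mapsto v^{(\lambda)}$ is concave.
\end{theorem}

\begin{proof}
Let $\lambda<\Lambda$. The maps $b\mapsto[b]^\lambda$ and $a\mapsto[a]_\Lambda$,
between $\Lambda$-solutions and $\lambda$-solutions, preserve order. They are
inverse to each other. Indeed, Lemma \ref{l:match}(i) with $z=y=b$ gives
$[[b]^\lambda]_\Lambda=b$, and Lemma \ref{l:match}(ii) gives
$[[a]_\Lambda]^\lambda=a$. For $\lambda'<\lambda$, Proposition \ref{p:extremal}
gives $[[b]^\lambda]^{\lambda'}=[b]^{\lambda'}$. It follows that
$$v^{(\lambda)}=[v^{(\Lambda)}]^\lambda,\qquad
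v^{(\Lambda)}=[v^{(\lambda)}]_\Lambda\qquad\text{whenever }\lambda<\Lambda .$$
This proves the first assertion and (i)--(iii).

The function $(\lambda,s)\mapsto\lambda^{1-q}s^q$ is jointly convex. Therefore,
if $\lambda_0<\lambda_1$, $0<\sigma<1$ and
$\lambda=(1-\sigma)\lambda_0+\sigma\lambda_1$, the function
$(1-\sigma)v^{(\lambda_0)}+\sigma v^{(\lambda_1)}$ is a $\lambda$-subsolution. It
lies below $v^{(\lambda_1)}$, so (iv) follows from (ii).
\end{proof}

\subsection{Removal of the source}
Every $v\in\CU_\mu$ is a free supersolution. Let $\pi v$ be the largest element
of $\CU(\Omega)$ below $v$. By Proposition \ref{p:extremal} with $\mu=0$, it
dominates every free subsolution lying below $v$. Put $\uv=[0]_1$, which is the
least element of $\CU_\mu$, and $V_\mu=\pi\uv$.

\begin{theorem}\label{t:source}
The map $\pi$ is an order isomorphism of $\CU_\mu$ onto
$\{h\in\CU(\Omega):h\ge V_\mu\}$, and
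\begin{equation}\label{pibound}
\pi v\le v\le\pi v+\uv .
\end{equation}
\end{theorem}

\begin{proof}
Clearly $\pi$ preserves order. The function $v-\uv$ is a free subsolution below
$v$, which gives \eqref{pibound}.

Suppose that $\pi\tilde v\le\pi v$. By \eqref{pibound}, $\tilde v\le2v$. If
$\tilde v\not\le v$, apply Lemma \ref{l:gap} to the pair $\tilde v,v$. On
$\{e>0\}$ we have $\pi\tilde v+e\le v+e\le\tilde v\le2v$. So, for large $A$,
$\pi\tilde v+e$ is a free subsolution below $\tilde v$, which is impossible. Thus
$\tilde v\le v$.

Finally let $h\in\CU(\Omega)$, $h\ge V_\mu$. Since $h+\uv$ is a
$1$-supersolution, $v=[h]_1$ exists and $v\le h+\uv$. Put $g=\pi v-h\ge0$; we
must show that $g=0$. We have $\Delta g=(h+g)^q-h^q\ge g^q$ and $g\le\uv$. Hence
$g\le V_\mu$. Since $h\ge V_\mu$, convexity gives
$\Delta g\ge(V_\mu+g)^q-V_\mu^q$. So $z=V_\mu+g$ is a free subsolution and
$z\le2\uv$. If $z\not\le\uv$, Lemma \ref{l:gap} gives $e\not\equiv0$ with
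$0\le e\le\uv$ and $\Delta e\ge q\uv^{\,q-1}e$. Then $\uv-e$ is a
$1$-supersolution, contrary to the minimality of $\uv$. Therefore $z\le\uv$, so
that $z\le V_\mu$ and $g=0$.
\end{proof}

In both ordered sets the limit of a bounded nondecreasing sequence is its least
upper bound. Hence $\pi$ and $\pi^{-1}$ preserve such limits.

\begin{definition}\label{d:prec}
Let $v\in\CU_\mu$ and $0\le F\in W^{1,1}_\loc(\Omega)$. We write $v\preceq F$ if
$v^{(\lambda)}\le F$ for some $\lambda>0$. We write $F\preceq v$ if, for every
$\kappa\in(0,1)$, there is $\Lambda>0$ such that $\kappa F\le v^{(\Lambda)}$.
\end{definition}

\begin{lemma}\label{l:prec}
{\rm(i)} If $v\preceq F\preceq\tilde v$, then $v\le\tilde v$.

{\rm(ii)} If $v\preceq F$, then $\liminf S_nF\ge\pi v$. If $F\preceq v$, then
$\limsup S_nF\le\pi v$.
\end{lemma}

\begin{proof}
(i) Suppose that $v^{(\lambda)}\le F$. For $\kappa<1$, the function
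$\kappa v^{(\lambda)}$ is a $\lambda$-subsolution lying below some
$\tilde v^{(\Lambda)}$. By Theorem \ref{t:scale}(ii),
$\kappa v^{(\lambda)}\le\tilde v^{(\lambda)}$. Let $\kappa\to1$.

(ii) Suppose that $v^{(\lambda)}\le F$; we may take $\lambda<1$. Put $h=\pi v$,
and let $h^{(\lambda)}$ be defined by Theorem \ref{t:scale} with $\mu=0$. It is a
$\lambda$-subsolution below $v$, so $h^{(\lambda)}\le v^{(\lambda)}\le F$. Hence
$S_nF\ge S_nh^{(\lambda)}$. The right-hand side increases to the least solution
of \eqref{ell} above $h^{(\lambda)}$, which is $h$.

Now suppose that $\kappa F\le v^{(\Lambda)}$; we may take $\Lambda>1$. Then
$\kappa S_nF\le S_n(\kappa F)\le S_nv^{(\Lambda)}$. Since $v^{(\Lambda)}$ is a
free supersolution, the right-hand side decreases to some $h\in\CU(\Omega)$ with
$h\le v^{(\Lambda)}$. By Theorem \ref{t:scale}(ii), $h\le v$, so $h\le\pi v$. Let
$\kappa\to1$.
\end{proof}

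\section{Integration in time}
Let $u$ be a solution of \eqref{fde}. If $\eta\in C_c^\infty(\Omega)$ and
$\eta\ge0$, then $|\Delta\eta^{2q'}|\le C\eta^{2q'm}$. H\"older's inequality
gives the estimate of Herrero and Pierre \cite{HP},
\begin{equation}\label{HP}
\Big|\frac d{dt}\int u\,\eta^{2q'}dx\Big|
\le C_\eta\Big(\int u\,\eta^{2q'}dx\Big)^m .
\end{equation}
Thus $u(\cdot,t)$ is bounded in $L^1_\loc(\Omega)$ as $t\to0$. It follows that
$W\in L^q_\loc(\Omega;C[0,t])$ for every $t<T$. Letting $s\to0$ in
$u(t)-u(s)=\Delta\int_s^tu^m$, we see that the initial trace $\mu$ exists and
that
\begin{equation}\label{Weq}
-\Delta W(t)+u(t)=\mu,\qquad 0<t<T .
\end{equation}
In particular $W(t)\in W^{1,1}_\loc(\Omega)$, and $W(t)\to0$ in this space as
$t\to0$. So the trace of $W(t)$ on a compact smooth hypersurface in $\Omega$ is
given by the pointwise integral $\int_0^tu^m\,ds$.

\note{Notation 3.1} We put
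$$\CP X=(X_t)_+^q-\Delta X,\qquad \theta(t)=(t/q')^{q'},$$
so that $(\theta')^q=\theta$. Convolution in $x$ with a standard mollifier of
radius $\eps$ is denoted by $J_\eps$.

\medskip
Equation \eqref{Weq} reads $\CP W=\mu$. The operator $\CP$ is convex and
$\CP0=0$. Hence, for $k\ge0$ and $0<\kappa<1$,
\begin{equation}\label{convex}
\CP\big((1+k)Y-kX\big)\ge(1+k)\CP Y-k\CP X,\qquad \CP(\kappa X)\le\kappa\CP X .
\end{equation}
If $\phi\ge0$ depends only on $x$, then, for $t>a$,
\begin{equation}\label{sep}
\CP\big(\lambda^{-1}\theta(t-a)\phi\big)=\lambda^{-1}\theta(t-a)E_\lambda\phi .
\end{equation}
By \eqref{Weq}, $\CP J_\eps W=J_\eps\mu+(J_\eps u^m)^q-J_\eps u$. Jensen's
inequality and the continuity of $u$ give
\begin{equation}\label{moll}
\CP J_\eps W\le J_\eps\mu,\qquad
\CP J_\eps W-J_\eps\mu\to0\ \text{ locally uniformly in }\Omega\times(0,T).
\end{equation}
Moreover, for every $t<T$,
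\begin{equation}\label{mollconv}
\max_{0\le r\le t}|J_\eps W(r)-W(r)|\to0\quad
\text{a.e. and in }L^q_\loc(\Omega).
\end{equation}

\begin{lemma}\label{l:comp}
Let $D$ be a bounded domain. Let $X,Y$ be continuous in $\bar D\times[a,b]$ and
of class $C^{2,1}$ in $D\times(a,b]$, with $X(a)\le Y(a)$.

{\rm(i)} If $\CP X\le\CP Y$ and $X\le Y$ on $\partial D\times[a,b]$, then
$X\le Y$.

{\rm(ii)} If $D$ is a ball, $Y_t\ge0$ and $\CP X\le\CP Y+1$, then $X-Y\le C$ on
$K\times[a,b]$ for every compact $K\subset D$, where $C=C(q,D,K,b-a)$.
\end{lemma}

\begin{proof}
Let $\psi=R^2-|x|^2$, with $R$ so large that $\psi>0$ on $\bar D$. In case (i)
put $\Phi=\sigma\psi$, $\sigma>0$. In case (ii) put
$\Phi=\theta(t-a+1)U+\psi$, where $U$ is the solution of \eqref{ell} in $D$ which
tends to infinity at $\partial D$.

If $X-Y-\Phi$ has a positive maximum, it is attained in $D\times(a,b]$. At that
point $X_t\ge Y_t+\Phi_t$ and $-\Delta X\ge-\Delta Y-\Delta\Phi$, so
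$\CP X\ge\CP Y+\CP\Phi$. This is impossible, since $\CP\Phi=2N\sigma$ in case (i)
and $\CP\Phi=2N$ in case (ii). Hence $X-Y\le\Phi$. In case (i) let $\sigma\to0$.
\end{proof}

\begin{lemma}\label{l:env}
Let $\omega$ be open, let $\mathcal F$ be a compact subset of $C^2(\omega)$, and
put $\phi=\max\mathcal F$. Let $g\in L^1_\loc(\omega)$. Suppose that for every
$x\in\omega$ there is $\Phi\in\mathcal F$ with $\Phi(x)=\phi(x)$ and
$\Delta\Phi(x)\ge g(x)$. Then $\Delta\phi\ge g$ in the sense of distributions.
The corresponding statement holds for minima.
\end{lemma}

\begin{proof}
The function $\phi$ is locally semiconvex. Hence $\Delta\phi$ is a measure with
nonnegative singular part. By Alexandrov's theorem its density at almost every
$x$ is the pointwise Laplacian of $\phi$. This is at least $\Delta\Phi(x)$,
because $\Phi$ touches $\phi$ from below at $x$.
\end{proof}

The next proposition brings $W$ within the scope of Section 2. Sub- and
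supersolutions refer to the initial trace $\mu$ of $u$.

\begin{proposition}\label{p:sandwich}
Let $0<s<t<T$ and $0<\kappa<1$.

{\rm(i)} For $\lambda=\theta(t-s)$ there is a $\lambda$-supersolution $y$ such
that $W(s)\le y\le W(t)$.

{\rm(ii)} For every sufficiently large $\Lambda$ there is a
$\Lambda$-subsolution $z$ such that $\kappa W(s)\le z\le W(s)$.
\end{proposition}

\begin{proof}
Let $\omega\Subset\Omega$ be open and let $\eps$ be small.

(i) For $\sigma>0$ put
$$\Phi_r=\frac{\lambda}{\theta(r-s)}\big(J_\eps W(r)+\sigma\big),\qquad
y_{\sigma,\eps}=\min_{s<r\le t}\Phi_r .$$
For $x\in\omega$ the minimum is attained at some $r$, which is bounded away from
$s$ uniformly in $x$. There $\partial_r\Phi_r(x)\le0$, that is,
$\partial_tJ_\eps W(x,r)\le\theta'(r-s)\,y_{\sigma,\eps}(x)/\lambda$. By
\eqref{moll},
$$-\Delta J_\eps W(x,r)\ge J_\eps\mu(x)-\delta_\eps
-\theta(r-s)\lambda^{-q}y_{\sigma,\eps}(x)^q ,$$
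where the constants $\delta_\eps\ge0$ tend to zero. We multiply by
$\lambda/\theta(r-s)$, which lies between $1$ and $y_{\sigma,\eps}(x)/\sigma$,
and apply Lemma \ref{l:env}. This gives
$$E_\lambda y_{\sigma,\eps}\ge J_\eps\mu-\delta_\eps\,y_{\sigma,\eps}/\sigma
\quad\text{in }\omega .$$
By \eqref{mollconv}, $y_{\sigma,\eps}$ converges almost everywhere to the
function $y_\sigma$ defined by the same formula with $W$ in place of $J_\eps W$.
Since $y_{\sigma,\eps}\le J_\eps W(t)+\sigma$, the convergence holds in
$L^q(\omega)$. Thus $y_\sigma$ is a $\lambda$-supersolution in $\Omega$ and
$W(s)\le y_\sigma\le W(t)+\sigma$. The decreasing limit of $y_\sigma$ as
$\sigma\to0$ has the required properties.

(ii) Write $\Lambda=\theta(A)$ and put
$$\Phi_r=\frac{\Lambda}{\theta(A+r)}\,J_\eps W(r),\qquad
z_\eps=\max_{0\le r\le s}\Phi_r .$$
If the maximum at $x$ is attained at $r>0$, then
$\partial_tJ_\eps W(x,r)\ge\theta'(A+r)z_\eps(x)/\Lambda$. By \eqref{moll},
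$$-\Delta\Phi_r(x)+\Lambda^{1-q}z_\eps(x)^q
\le\frac{\Lambda}{\theta(A+r)}\,J_\eps\mu(x)\le J_\eps\mu(x).$$
The same holds if $r=0$, because $\Phi_0\equiv0$. By Lemma \ref{l:env},
$E_\Lambda z_\eps\le J_\eps\mu$. By \eqref{mollconv}, $z_\eps$ converges in
$L^q_\loc$ to a $\Lambda$-subsolution $z$ with
$$\frac{\theta(A)}{\theta(A+s)}\,W(s)\le z\le W(s).$$
The factor on the left tends to $1$ as $A\to\infty$.
\end{proof}

In particular, every admissible measure satisfies the standing assumption of
Section 2.

\section{The lateral trace}
\subsection{Construction of the trace}

\begin{theorem}\label{t:vt}
Let $u$ be a solution with initial trace $\mu$. There is a unique nondecreasing,
left continuous family $\{v_t\}_{0<t<T}\subset\CU_\mu$ such that
\begin{equation}\label{vt}
v_s\preceq W(t)\quad\text{and}\quad W(s)\preceq v_t\qquad
\text{whenever }0<s<t<T .
\end{equation}
\end{theorem}

\begin{proof}
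For $s<t$ let $\lambda$ and $y$ be as in Proposition \ref{p:sandwich}(i). Define
$v_{s,t}\in\CU_\mu$ by $v_{s,t}^{(\lambda)}=[y]^\lambda$. Then
$v_{s,t}\preceq W(t)$. The subsolutions $z$ of Proposition \ref{p:sandwich}(ii)
lie below $y$, so $z\le v_{s,t}^{(\Lambda)}$ by Lemma \ref{l:match}(i). Thus
$$W(s)\preceq v_{s,t}\preceq W(t).$$
By Lemma \ref{l:prec}(i), $v_{r,r'}\le v_{s,t}$ whenever $r'\le s$.

Put $v_t=\sup\{v_{r,r'}:r<r'<t\}$. If $t_k$ increases strictly to $t$, then $v_t$
is the limit of the nondecreasing sequence $v_{t_k,t_{k+1}}$, which is bounded by
$v_{t,t'}$ for $t'>t$. Hence $v_t\in\CU_\mu$. The family is nondecreasing and
left continuous. If $s<r<t$, then $v_s\le v_{s,t}\preceq W(t)$ and
$W(s)\preceq v_{s,r}\le v_t$. This proves \eqref{vt}.

If $\{\tilde v_t\}$ is another such family and $s<r<t$, then
$v_s\preceq W(r)\preceq\tilde v_t$. Hence $v_s\le\tilde v_t$, and
$v_t\le\tilde v_t$ by left continuity. The reverse inequality follows by
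symmetry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:trace}]
Put $h_t=\pi v_t$. This is a path, defined without reference to $\{D_n\}$. By
\eqref{vt} and Lemma \ref{l:prec}(ii), for $s<t<t'$,
$$h_s\le\liminf S_nW(t)\le\limsup S_nW(t)\le h_{t'} .$$
By monotonicity, $h_{t'}\downarrow h_t$ as $t'\downarrow t$, except for countably
many $t$. For the other values of $t$ we obtain \eqref{trdef} pointwise. The
convergence is locally uniform, by the Keller--Osserman bound and elliptic
estimates. Two paths which agree outside a countable set coincide.
\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem \ref{t:unique}]
If $W\le\tilde W$, then $h_t\le\tilde h_t$ by \eqref{trdef} and left continuity.
Conversely, assume that $h_t\le\tilde h_t$ for all $t$. By Theorem
\ref{t:source}, the families of Theorem \ref{t:vt} satisfy $v_t\le\tilde v_t$.
Fix $\kappa\in(0,1)$ and $\tau>0$, and put
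$$t_j=j\tau,\qquad X(t)=\kappa W(t),\qquad Y(t)=\tilde W(t+3\tau).$$
We prove by induction that $X\le Y$ on $I=[t_j,t_{j+1}]$, as long as
$t_{j+4}<T$. Letting $\tau\to0$ and $\kappa\to1$ will then give $W\le\tilde W$.

Since $X(0)=0$, we may assume that $X(t_j)\le Y(t_j)$. Put
$v=\tilde v_{t_{j+2}}$. By \eqref{vt}, $W(t_{j+1})\preceq v\preceq
\tilde W(t_{j+3})$. So there are $0<\lambda<\Lambda$ such that
\begin{equation}\label{XY}
X\le v^{(\Lambda)},\qquad Y\ge v^{(\lambda)}\qquad\text{in }\Omega\times I .
\end{equation}
For $k\ge0$ put $Y_k=(1+k)Y-kX$.

\note{Assertion} \emph{If $Y_k\ge v^{(\lambda/2)}$ in $\Omega\times I$, then
$Y_k\ge v^{(\lambda)}$ in $\Omega\times I$.}

\medskip
Let $\omega\Subset\Omega$ be open. By \eqref{convex} and \eqref{moll},
$$\CP J_\eps Y_k\ge J_\eps\mu-\delta_\eps\quad\text{in }
\omega\times(t_j,t_{j+1}],\qquad\delta_\eps\to0 .$$
Here the second part of \eqref{moll} is needed only for $\tilde W$, at times in
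$[t_{j+3},t_{j+4}]$. Put
$$f=\lambda^{1-q}(v^{(\lambda)})^q,\qquad
\zeta_\eps=\max_{t\in I}\big(J_\eps v^{(\lambda)}-J_\eps Y_k(t)\big)_+ .$$
We have $Y_k(t_j)\ge Y(t_j)\ge v^{(\lambda)}$. Hence, if $\zeta_\eps(x)>0$, the
maximum is attained at some $t>t_j$, where $\partial_tJ_\eps Y_k\le0$. At
$(x,t)$ we then have $-\Delta J_\eps Y_k\ge J_\eps\mu-\delta_\eps$, and so
$$\Delta\big(J_\eps v^{(\lambda)}-J_\eps Y_k\big)\ge J_\eps f-\delta_\eps .$$
Lemma \ref{l:env}, with the zero function added to the family, gives
$\Delta\zeta_\eps\ge(J_\eps f-\delta_\eps)\chi_{\{\zeta_\eps>0\}}$. By
\eqref{mollconv} and Fatou's lemma,
$$\Delta\zeta\ge f\chi_{\{\zeta>0\}}\quad\text{in }\Omega,\qquad
\text{where }\ \zeta=\max_{t\in I}\big(v^{(\lambda)}-Y_k(t)\big)_+ .$$
The function $y=v^{(\lambda)}-\zeta$ satisfies $y\ge v^{(\lambda/2)}$ and
$$E_\lambda y\ge\mu-f+f\chi_{\{\zeta>0\}}+\lambda^{1-q}y^q\ge\mu .$$
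By Theorem \ref{t:scale}(iii), $y\ge v^{(\lambda)}$. Thus $\zeta=0$, which proves
the assertion.

\medskip
Define $\eta>0$ by $(1+\eta)\lambda=\lambda/2+\eta\Lambda$. Suppose that
$Y_k\ge v^{(\lambda)}$ in $\Omega\times I$, and let $1+k'=(1+\eta)(1+k)$. By
\eqref{XY} and Theorem \ref{t:scale}(iv),
$$Y_{k'}=(1+\eta)Y_k-\eta X\ge(1+\eta)v^{(\lambda)}-\eta v^{(\Lambda)}
\ge v^{(\lambda/2)} .$$
By the assertion, $Y_{k'}\ge v^{(\lambda)}$. Starting from $Y_0=Y$, we find that
$Y_k=Y+k(Y-X)\ge0$ for a sequence $k\to\infty$. Hence $X\le Y$ on $I$.

Finally, if the two lateral traces are equal, then $W=\tilde W$, and so
$u=\tilde u$.
\end{proof}

\subsection{The boundary value problem}
We need two known interior estimates for positive smooth solutions of
\eqref{fde}. First, if $r>\max(1,N(1-m)/2)$, $s<t$ and
$\gamma=1/(2r-N(1-m))$, then
\begin{equation}\label{smoothing}
\sup_{B_R}u(t)\le C(t-s)^{-N\gamma}\Big(\int_{B_{2R}}u(s)^r\Big)^{2\gamma}
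+C\Big(\frac{t-s}{R^2}\Big)^{q'} ,
\end{equation}
see \cite[Theorem 2.1]{BV}. Second, a locally bounded family of solutions is
locally equicontinuous \cite{Sa}.

\begin{lemma}\label{l:compact}
Let $\mu$ be admissible, let $\eps_n\to0$ with
$0<\eps_n<\operatorname{dist}(D_n,\partial\Omega)$, and let $T_n\uparrow T$. Let
$u_n$ be a positive smooth solution in $D_n\times[0,T_n]$ with initial value
$\mu_n=J_{\eps_n}\mu+\eps_n$. Then a subsequence converges locally uniformly in
$\Omega\times(0,T)$ to a solution $u$ with initial trace $\mu$, and
$W_n(t)\to W(t)$ in $L^1_\loc(\Omega)$ for every $t<T$.
\end{lemma}

\begin{proof}
Let $u_0$ be a solution with initial trace $\mu$, and let $W_0$ be its time
integral. Write $J_n=J_{\eps_n}$. Fix a ball $B\Subset\Omega$ and $\tau>0$ so
small that $3\tau<T$ and $u_0$ is defined beyond time $3\tau$. Below, $n$ is
large and the constants do not depend on $n$.

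We have $\CP W_n=\mu_n$. By \eqref{moll}, Lemma \ref{l:comp}(ii) applies on
$[0,2\tau]$, in a slightly larger ball, to the pairs $(J_nW_0,W_n)$ and
$(W_n,J_nW_0(\cdot+\tau))$. The difference $W_0(t+\tau)-W_0(t)$ is locally
bounded for $\tau\le t\le2\tau$. Hence $\Phi=W_n-J_nW_0$ is bounded in
$B\times[\tau,2\tau]$. By \eqref{Weq}, $u_n=\eps_n+J_nu_0+\Delta\Phi$. So there
is a constant $M$ such that
$$|\Phi|\le M,\qquad u_n\le M+\Delta\Phi\qquad\text{in }B\times[\tau,2\tau].$$
Put $\Psi=M+1-\Phi$, so that $1\le\Psi\le2M+1$ and $-\Delta\Psi\ge u_n-M$. The
classical inequality $\int(-\Delta\Psi/\Psi)\phi^2\le\int|\nabla\phi|^2$ gives
\begin{equation}\label{traceineq}
\int u_n(t)\phi^2\le C\int\big(|\nabla\phi|^2+\phi^2\big)\qquad
\forall\phi\in C_c^\infty(B),\ \ \tau\le t\le2\tau .
\end{equation}

Let $r>1-m$, $r\ne1$, and $\eta\in C_c^\infty(B\times(\tau,2\tau))$. Multiplying
\eqref{fde} by $u_n^{r-1}\eta^2$ and integrating by parts, we obtain
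$$\iint u_n^{r+m-3}|\nabla u_n|^2\eta^2
\le C\iint\big(u_n^r|\eta\eta_t|+u_n^{r+m-1}|\nabla\eta|^2\big).$$
Together with \eqref{traceineq} for $\phi=u_n^{(r+m-1)/2}\eta$, this yields
$$\iint u_n^{r+m}\eta^2\le C\iint_{\operatorname{supp}\eta}(1+u_n^r).$$
By \eqref{traceineq}, $\{u_n\}$ is bounded in $L^1_\loc(B\times(\tau,2\tau))$. We
start from some $r\in(1-m,1)$ and iterate. It follows that $\{u_n\}$ is bounded
in $L^r_\loc(B\times(\tau,2\tau))$ for every finite $r$. Apply \eqref{smoothing}
from a suitable time $s_n\in(5\tau/4,7\tau/4)$. Since $B$ and $\tau$ are
arbitrary, $\{u_n\}$ is locally bounded in $\Omega\times(0,T)$. Hence a
subsequence converges locally uniformly to a solution $u$.

By \eqref{HP}, $u_n(t)$ is bounded in $L^1_\loc(\Omega)$, uniformly for small
$t$. So $\int_0^\sigma\int_Ku_n^m\le C_K\sigma$ for compact $K$ and small
$\sigma$, and therefore $W_n(t)\to W(t)$ in $L^1_\loc$. Passing to the limit in
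\eqref{Weq}, we see that the initial trace of $u$ is $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:exist}]
By Proposition \ref{p:sandwich}(i) the results of Section 2 apply to $\mu$. In
particular $\uv$ and $V_\mu$ exist. The lateral trace of a solution is $\pi v_t$,
so the condition is necessary.

Conversely, let $\{h_t\}$ be a path with $h_t\ge V_\mu$. Put $v_t=\pi^{-1}h_t$
for $t>0$ and $v_t=0$ for $t\le0$. By Theorem \ref{t:vt}, it suffices to
construct a solution with initial trace $\mu$ which satisfies \eqref{vt}.

\note{The approximate problems} Enumerate the pairs $(t,A)$, where $t\in(0,T)$ is
rational and $A$ is a positive integer with $\Lambda:=\theta(A)\ge1$. For such a
pair put $v=v_t^{(\Lambda)}$ and
$$e_\eps=\Lambda^{1-q}\big(J_\eps(v^q)-(J_\eps v)^q\big).$$
Then $e_\eps\ge0$ and $e_\eps\to0$ in $L^1_\loc(\Omega)$. Let $G_n$ be the Green
operator of $D_n$. Choose $\eps_n<\min(1/n,\operatorname{dist}(D_n,\partial
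\Omega))$ so small that
\begin{equation}\label{epsn}
\|G_n(e_{\eps_n}+\eps_n)\|_{L^1(D_n)}\le1/n\quad\text{for the first $n$ pairs.}
\end{equation}
Write $J_n=J_{\eps_n}$ and $\mu_n=J_n\mu+\eps_n$. Let $T_n\uparrow T$, $T_n<T$,
and let $\gamma_n$ be a smooth probability density supported in $(0,1/n)$. On
$\partial D_n\times[0,T_n]$ put
$$b_n(t)=\int J_nv_{t-r}\,\gamma_n(r)\,dr+\mu_n^m\int_0^te^{-r/\sigma_n}dr ,$$
where $\sigma_n>0$ is so small that the last term is at most $1/n$. Then $b_n$ is
smooth, $\partial_tb_n>0$, $b_n(0)=0$, $\partial_tb_n(0)=\mu_n^m$, and
\begin{equation}\label{bn}
J_nv_{t-1/n}\le b_n(t)\le J_nv_t+1/n .
\end{equation}
Let $u_n$ solve \eqref{fde} in $D_n\times(0,T_n]$, with $u_n(0)=\mu_n$ and
$u_n^m=\partial_tb_n$ on $\partial D_n$. The data are positive and continuous on
the parabolic boundary, so the problem is uniformly parabolic. Its solution is
positive, continuous up to the boundary and smooth in $D_n\times[0,T_n]$. We have
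$\CP W_n=\mu_n$ in $D_n$ and $W_n=b_n$ on $\partial D_n$. Let $u$ be the limit
given by Lemma \ref{l:compact}.

\note{The lower bound} Let $s<t<T$. Choose $s'\in(s,t)$ such that
$\lambda:=\theta(t-s')\le1$, and put
$$X(r)=\lambda^{-1}\theta(r-s')\,J_nv_s^{(\lambda)},\qquad s'\le r\le t .$$
By \eqref{sep} and Jensen's inequality, $\CP X\le\mu_n$. Also $X(s')=0$. For
large $n$, \eqref{bn} gives $X\le J_nv_s\le b_n$ on $\partial D_n\times[s',t]$.
By Lemma \ref{l:comp}(i), $J_nv_s^{(\lambda)}\le W_n(t)$. In the limit we obtain
$v_s\preceq W(t)$.

\note{The upper bound} Let $(t,A)$ be one of the pairs above, and put
$$\phi_n=J_nv_t^{(\Lambda)}+1/n+G_n(e_{\eps_n}+\eps_n),\qquad
Y(r)=\Lambda^{-1}\theta(A+r)\phi_n,\quad0\le r\le t .$$
Then $E_\Lambda\phi_n\ge\mu_n$, so $\CP Y\ge\mu_n$ by \eqref{sep}. By \eqref{bn},
$Y\ge b_n$ on $\partial D_n\times[0,t]$. Hence $W_n(t)\le Y(t)$. By \eqref{epsn},
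$\phi_n\to v_t^{(\Lambda)}$ in $L^1_\loc(\Omega)$, and therefore
$$\frac{\theta(A)}{\theta(A+t)}\,W(t)\le v_t^{(\Lambda)} .$$
Since $A$ may be arbitrarily large, $W(t)\preceq v_t$ for rational $t$. By
monotonicity, $W(s)\preceq v_t$ for all $s<t$. This proves \eqref{vt}.
\end{proof}

\section{The precise lateral trace}
In this section $\Omega$ is a bounded $C^2$ domain. Its Green and Poisson
operators are denoted by $G$ and $P$. We use the following known facts about
\eqref{ell}.
\begin{description}
\item[A] The map $h\mapsto\tr h$ is an order isomorphism of $\CU(\Omega)$ onto
$\Mq$. For $q<(N+1)/(N-1)$ see \cite{MV1}. For larger $q$ this is proved in
\cite[Theorems 1.3, 1.4 and Section 5]{MV} for $\sigma$-moderate solutions, that
is, increasing limits of solutions which have a harmonic majorant. By \cite{Ma},
every element of $\CU(\Omega)$ is $\sigma$-moderate.
\item[B] If $\xi$ is singular for $\tr h$, then
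$\int_{\Sigma_\beta(Q)}h\,dS\to\infty$ as $\beta\to0$, for every $q$-open
neighborhood $Q$ of $\xi$. If $\xi$ is regular, these integrals remain bounded
for some such $Q$. See \cite{MV1} and \cite[Theorem 1.1 and Section 5]{MV}.
\item[C] The measure $\nu=\tr h$ is finite if and only if
$\int_{\Sigma_\beta}h\,dS$ remains bounded. In that case $h\le P\nu$, and
$h\,dS|_{\Sigma_\beta}\to\nu$ weakly. A finite measure belongs to $\Mq$ if and
only if it vanishes on the sets of $\Capq$-capacity zero. See \cite{MV2,MV}.
\end{description}

\begin{proof}[Proof of Theorem \ref{t:smooth}]
Part (i) follows from {\bf A} and Theorems \ref{t:trace}--\ref{t:exist}, because
an order isomorphism preserves least upper bounds.

Suppose that $\int\rho\,d\mu<\infty$. The construction in Proposition
\ref{p:extremal} gives $\uv\le G\mu$. By the standard estimate of the Green
function,
\begin{equation}\label{Gmu}
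\int_{\Sigma_\beta}G\mu\,dS\le C\int\min(\beta,\rho)\,d\mu\to0
\quad\text{as }\beta\to0 .
\end{equation}
The function $V_\mu$ is subharmonic and $0\le V_\mu\le G\mu$, so $V_\mu=0$. Let
$s<t<t'$. By \eqref{vt}, Theorem \ref{t:scale}(i) and \eqref{pibound}, there are
constants $c,C>0$ such that
\begin{equation}\label{twosided}
c\,h_s\le W(t)\le C\,(h_{t'}+G\mu).
\end{equation}
Part (ii) now follows from {\bf B} and \eqref{Gmu}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:radon}]
We begin with an elliptic statement.

\note{Assertion} \emph{Let $v\in\CU_\mu$ and $h=\pi v$. If $\nu=\tr h$ is finite,
then $v^{(\lambda)}dS|_{\Sigma_\beta}\to\nu$ weakly, for every $\lambda>0$.}

\medskip
By \eqref{pibound}, $h\le v\le P\nu+G\mu$. If $\lambda\ge1$, then $v^{(\lambda)}$
is the limit of the $\lambda$-solutions in $D_n$ with boundary data $v$. By the
maximum principle, $h\le v^{(\lambda)}\le P\nu+G\mu$.

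If $\lambda<1$, let $g\in\CU(\Omega)$ have trace $\nu/\lambda$. Then
$E_\lambda(\lambda g)=0$, and $\lambda g$ has boundary values $\nu$. By
comparison $\lambda g\le h\le v$, so
$\lambda g\le v^{(\lambda)}\le P\nu+G\mu$. In both cases the assertion follows
from {\bf C} and \eqref{Gmu}.

\medskip
Now let $u$ be a solution with initial trace $\mu$, and suppose that all the
measures $\nu_t$ are finite. By {\bf A} and {\bf C}, $\nu_s\uparrow\nu_t$ as
$s\uparrow t$. So there is a unique Radon measure $\ell_u$ on
$\partial\Omega\times[0,T)$ such that $\nu_t=\ell_u(\,\cdot\times[0,t))$. By
\eqref{vt} and the assertion, the measures $W(t)\,dS|_{\Sigma_\beta}$ are
bounded, and each of their weak limit points lies between $\nu_s$ and $\nu_{t'}$
whenever $s<t<t'$. Hence they converge to $\nu_t$ for all but countably many $t$.
This implies \eqref{radon} with $\ell=\ell_u$.

Suppose that $\ell$ satisfies the capacity condition. By {\bf C}, the measures
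$\ell(\,\cdot\times[0,t))$ are $q$-perfect. By Theorem \ref{t:smooth} they form
the precise lateral trace of a solution $u$ with initial trace $\mu$. Then
$\ell_u=\ell$, and \eqref{radon} holds.

Conversely, let $u$ have initial trace $\mu$ and satisfy \eqref{radon}. Then
$\int_{\Sigma_\beta}W(t)\,dS$ remains bounded for every $t<T$. By
\eqref{twosided} and {\bf C}, every $\nu_s$ is finite and vanishes on the sets of
capacity zero. Hence $\ell=\ell_u$, and $\ell$ satisfies the capacity condition.
Moreover $\ell$ determines the lateral trace, so $u$ is unique by Theorem
\ref{t:unique}.
\end{proof}

\note{Remark} The measure $\ell$ may be concentrated at a single time. For
$\ell=\nu\otimes\delta_0$, Theorem \ref{t:radon} solves the problem with zero
lateral values and a measure $\nu$ on the corner $\partial\Omega\times\{0\}$.
Every finite $\nu$ is allowed if $m>(N-1)/(N+1)$. For the other values of $m$,
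the measure must vanish on the sets of $C_{2m,1/(1-m)}$-capacity zero, and this
is sufficient.

\end{document}
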